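# Steady Boltzmann flow past an obstacle at arbitrary Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the kinetic counterpart of Leray's existence theorem for steady viscous flow. For every smooth obstacle in $\mathbb R^3$ and every Reynolds number, the stationary hard-sphere Boltzmann equation with diffuse reflection has a nonnegative solution at all small Knudsen numbers. Along subsequences these solutions converge strongly to steady Navier–Stokes–Fourier flows, and the force on the obstacle converges. Every nondegenerate fluid solution is the limit of a locally unique family of kinetic solutions. Existence, convergence and local uniqueness also hold in bounded domains with arbitrarily large wall data.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a connected open set with compact $C^\infty$ boundary and outward normal $n$. We consider two cases:

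- **(E)** $\Omega$ is an exterior domain and $U\in\mathbb R^3\setminus\{0\}$.
- **(B)** $\Omega$ is bounded and $U=0$.

Let $u_w,\theta_w$ be smooth on $\partial\Omega$, with $u_w\cdot n=0$. Write $M_{\rho,u,T}(\xi)$ for the Maxwellian with density $\rho$, velocity $u$ and temperature $T$. Put $T_w=1+\varepsilon\theta_w$ and $M_w=\sqrt{2\pi/T_w}\,M_{1,\varepsilon u_w,T_w}$. With $Q$ the symmetric hard-sphere collision operator, the problem is
$$
\xi\cdot\nabla_xF=\varepsilon^{-1}Q(F,F)\ \text{ in }\Omega,\qquad F|_{\xi\cdot n<0}=M_w\int_{\xi\cdot n>0}F\,\xi\cdot n\,d\xi\ \text{ on }\partial\Omega, \tag{1.1}
$$
$$
F\to M_{1,\varepsilon U,1}\ \text{ at infinity in (E)},\qquad \iint F=|\Omega|\ \text{ in (B)}. \tag{1.2}
$$
The formal limit, with the viscosity $\eta$ and diffusivity $\kappa$ defined in Section 2, is
$$
\begin{gathered}(U+u)\cdot\nabla u+\nabla\pi=\eta\Delta u,\qquad \operatorname{div}u=0,\qquad (U+u)\cdot\nabla\theta=\kappa\Delta\theta,\\ (u,\theta)|_{\partial\Omega}=(u_w-U,\theta_w).\end{gathered} \tag{1.3}
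$$
For a fixed obstacle, the Reynolds number is proportional to $|U|/\eta$.

### Previous results

Leray [15] solved the steady Navier–Stokes problem in both geometries for data of any size. The kinetic theory in general domains has required small data.

- Ukai and Asano [16] treated a convex obstacle at fixed Knudsen number, with small velocity at infinity.
- Esposito, Guo, Kim and Marra [5] proved the steady limit in bounded domains with walls at rest, assuming that $\theta_w$ and the body force are small.
- Esposito, Guo and Marra [6] proved it in case (E), with an error estimate, for $u_w=0$, $\theta_w=0$ and $0<|U|\ll1$. To my knowledge this is the best previous result for steady flow past an obstacle.
- Guo and Jung [12] allow large $U$, but for the time-dependent problem on a finite interval.

There are also results in special geometries, such as slabs [7] and coaxial cylinders [1]. Here we remove all smallness assumptions on $U,u_w,\theta_w$ in general domains.

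### The result

Set
$$
c=\varepsilon U,\qquad v=\xi-c,\qquad \mu=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad F=\mu+\varepsilon\sqrt\mu f .
$$
We regard $f$ as a function of $(x,v)$. The equation becomes
$$
\xi\cdot\nabla f+\varepsilon^{-1}Lf=\Gamma(f,f),
$$
where $\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g)$ and $L=-2\Gamma(\sqrt\mu,\cdot)=\nu-K$. Let $P$ be the orthogonal projection onto $\ker L$, and let $f^\perp=f-Pf$. Define $y=y[f]=(u,\theta)$ and $p=p[f]$ by
$$
Pf=\mathfrak m(y)+p\sqrt\mu,\qquad \mathfrak m(y)=\Big(u\cdot v+\theta\,\frac{|v|^2-5}{2}\Big)\sqrt\mu .
$$
With $w=\langle v\rangle^3$, put
$$
|f|_\nu^2=\int\nu f^2dv,\qquad \|f\|_s=\big\||f|_\nu\big\|_{L^s(\Omega)},\qquad \|f\|_w=\operatorname{ess\,sup}w|f| .
$$
A bar denotes the mean over $\Omega$ in case (B), and stands for $0$ in case (E).

Let $\mathcal S$ be the set of weak solutions $Y=(u,\theta)$ of (1.3) with $Y\in L^4$ and $\nabla Y\in L^2$. Put $f_Y=\mathfrak m(Y)+\bar\theta\sqrt\mu$. We call $Y$ *nondegenerate* if the linearization of (1.3) at $Y$, with zero boundary values, has no nonzero solution in this class.

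**Theorem.** *In either case, let $U,u_w,\theta_w$ be of arbitrary size. There are $\varepsilon_0,C>0$ with the following properties.*

1. *For $0<\varepsilon<\varepsilon_0$, problem (1.1)–(1.2) has a solution $F_\varepsilon=\mu+\varepsilon\sqrt\mu f_\varepsilon\ge0$ with*
$$
\|f_\varepsilon\|_4+\|f_\varepsilon\|_6+\varepsilon^{-1}\|f_\varepsilon^\perp\|_2+\varepsilon^{1/2}\|f_\varepsilon\|_w\le C. \tag{1.4}
$$
*In case (E), $\|1_{|x|>R}f_\varepsilon\|_w\to0$ as $R\to\infty$.*

2. *Every sequence $\varepsilon\to0$ has a subsequence along which $\|f_\varepsilon-f_Y\|_4\to0$ for some $Y\in\mathcal S$. In case (E), along this subsequence,*
$$
\varepsilon^{-2}\int_{\partial\Omega}\int\xi\,(\xi\cdot n)F_\varepsilon\,d\xi\,dS\ \longrightarrow\ \int_{\partial\Omega}\big(\pi I-\eta(\nabla u+\nabla u^T)\big)n\,dS. \tag{1.5}
$$

3. *If $Y\in\mathcal S$ is nondegenerate, the whole family can be chosen to converge to $f_Y$. Any two families of solutions that satisfy a bound (1.4) and converge to $f_Y$ in $\|\cdot\|_4$ coincide for small $\varepsilon$.*

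Parts 1 and 2 assume no uniqueness, stability or nondegeneracy of the fluid flow. The threshold $\varepsilon_0$ depends on the data. We do not give a rate of convergence or treat body forces.

### Method

We adapt the key idea of Jiang, Wang and Zhou [14], which they take from Carrapatoso, Gallagher and Tristani [3]. The kinetic solution is a fixed point in a norm that combines a fluid-level norm with a stronger norm weighted by a power of $\varepsilon$. The only interaction that is not small is then the one with the fluid solution. In [3, 14] it becomes a contraction after time is cut into finitely many intervals.

We cut *space* into finitely many small cubes and a far region. Once the averages on the cubes are prescribed, the problem is a contraction. There is no causal order among the cubes, so we determine their averages simultaneously, by Brouwer degree.

This requires a linear theory in $L^4$ that is uniform in $\varepsilon$ for every $U$, which we prove in Sections 3 and 4. The $L^2$–$L^6$–$L^\infty$ scaling comes from [5, 10]. The $L^4$ framework for the fluid problem is Galdi's [8]. The truncation used for positivity follows Arkeryd and Nouri; see [6].

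Constants in $\lesssim$ may depend on $\Omega,U,u_w,\theta_w$, but not on $\varepsilon$, which is always small.

## 2. Preliminaries and the fluid problem

### Standard kinetic facts

Write $\langle\cdot,\cdot\rangle$ and $(\cdot,\cdot)$ for the scalar products of $L^2_v$ and $L^2_{x,v}$. Put $\|g\|_*=\|\nu^{-1/2}g\|_{L^2_{x,v}}$. For functions of $x$ alone, $\|\cdot\|_s$ is the usual $L^s$ norm.

We use the following facts [2, 4, 10, 11]. One has $\nu\simeq\langle v\rangle$, $\nu\ge\nu_0>0$ and $\langle Lf,f\rangle\simeq|f^\perp|_\nu^2$. The kernel $\mathsf k$ of $K$ satisfies
$$
|\mathsf k(v,v')|\Big(1+\frac{w(v)}{w(v')}\Big)\lesssim\frac{e^{-|v-v'|^2/10}}{|v-v'|},\qquad \int|\mathsf k(v,v')|\frac{w(v)}{w(v')}\,dv'\lesssim\langle v\rangle^{-1}. \tag{2.1}
$$
Moreover $P\Gamma=0$, and
$$
\|\nu^{-1/2}\Gamma(f,g)\|_{L^2_v}\lesssim|f|_\nu|g|_\nu,\qquad \|\nu^{-1}\Gamma(f,g)\|_w\lesssim\|f\|_w\|g\|_w. \tag{2.2}
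$$
For $f,g\in\ker L$ one has $\Gamma(f,g)=\frac12L(fg/\sqrt\mu)$. In particular, $\Gamma(Pf,Pg)$ depends only on $y[f]$ and $y[g]$.

Kinetic solutions lie in
$$
\mathcal W=\{f:\|f\|_w+\|\nu^{-1}\xi\cdot\nabla f\|_w<\infty\}.
$$
Such functions are absolutely continuous on almost every characteristic. They have traces with $w|f|\le\|f\|_w$, and they satisfy Green's formula.

The functions $\mathsf A=(v\otimes v-\frac13|v|^2I)\sqrt\mu$ and $\mathsf B=\frac12v(|v|^2-5)\sqrt\mu$ are orthogonal to $\ker L$. Set
$$
\eta=\tfrac1{10}\sum_{i,j}\langle\mathsf A_{ij},L^{-1}\mathsf A_{ij}\rangle,\qquad \kappa=\tfrac2{15}\sum_i\langle\mathsf B_i,L^{-1}\mathsf B_i\rangle .
$$
We give $\mathbb R^4$ the scalar product $y\cdot\phi=\langle\mathfrak m(y),\mathfrak m(\phi)\rangle=u\cdot\phi_u+\frac52\theta\phi_\theta$. Let
$$
\mathcal V=\{\phi\in C_c^\infty(\Omega;\mathbb R^4):\operatorname{div}\phi_u=0\},\qquad \mathfrak a(y,\phi)=\int\eta\nabla u:\nabla\phi_u+\tfrac52\kappa\nabla\theta\cdot\nabla\phi_\theta .
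$$
For $\phi\in\mathcal V$ we have $v\cdot\nabla\mathfrak m(\phi)=\mathsf A:\nabla\phi_u+\mathsf B\cdot\nabla\phi_\theta$. For $\operatorname{div}u=0$ and $Z\in L^4$, the usual Gaussian computations [2] give
$$
\begin{aligned}\big(L^{-1}v\cdot\nabla\mathfrak m(y),\,v\cdot\nabla\mathfrak m(\phi)\big)&=\mathfrak a(y,\phi),\\ \big(L^{-1}\Gamma(\mathfrak m(Z),\mathfrak m(Z)),\,v\cdot\nabla\mathfrak m(\phi)\big)&=\int Z\cdot(Z_u\cdot\nabla)\phi .\end{aligned} \tag{2.3}
$$

### Standard fluid facts

Let $\mathcal H$ be the space of $y\in\dot H^1(\mathbb R^3;\mathbb R^4)\subset L^6$ that vanish outside $\Omega$ and have $\operatorname{div}u=0$. We use three facts from [9, Chapters III, IX, X].

**(F1)** $\mathcal V$ is dense in $\mathcal H$.

**(F2)** For $1<s<\infty$, every $a\in L^s(\Omega)$ with $\bar a=0$ equals $\operatorname{div}\psi$ for some $\psi\in\dot W_0^{1,s}(\Omega)$ with $\|\nabla\psi\|_s\lesssim\|a\|_s$. In a bounded domain, $\psi\in C_c^\infty$ if $a\in C_c^\infty$. By duality, if $s\in\{4,6\}$, $p\in L^s$ and $\nabla p=\operatorname{div}G+g$ in $\Omega$, then
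$$
\|p-\bar p\|_s\lesssim\|G\|_s+\|g\|_{3s/(3+s)}. \tag{2.4}
$$

**(F3)** The field $u_w-U$ has zero flux through each component of $\partial\Omega$. It therefore has a smooth divergence-free extension $u_0$ of bounded support (Hopf's extension) such that
$$
\Big|\int u_0\cdot(u\cdot\nabla)u\Big|\le\tfrac\eta2\|\nabla u\|_2^2\qquad\text{for }(u,\theta)\in\mathcal H .
$$

Fix a smooth extension $\theta_0$ of $\theta_w$ with bounded support, and put $y_0=(u_0,\theta_0)$. Let $\mathbb P$ be the Leray projection on $\mathbb R^3$.

**Lemma 1.** *Assume (E).*

*(a) For $a\in\dot H^1(\mathbb R^3)$, one has $\|a\|_4\lesssim\|\nabla a\|_2^{3/4}\|U\cdot\nabla a\|_{\dot H^{-1}}^{1/4}$.*

*(b) Suppose $y\in L^6(\mathbb R^3)$ and $|\int y\cdot(U\cdot\nabla)\phi|\le N\|\nabla\phi\|_2$ for all $\phi\in\mathcal V$. Then $\|U\cdot\nabla(\mathbb Pu,\theta)\|_{\dot H^{-1}}\lesssim N+\|y\|_6$.*

*Proof.* (a) The multiplier $(|k|+|U\cdot k|/|k|)^{-1}$ exceeds $t$ only on $\{|k|<t^{-1},\ |U\cdot k|<t^{-2}\}$. Hence it belongs to $L^{4,\infty}$. Such multipliers map $L^2$ to $L^4$ [13]. Thus $\|a\|_4\lesssim\|\nabla a\|_2+\|U\cdot\nabla a\|_{\dot H^{-1}}$. Optimize over dilations.

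(b) Let $\phi\in C_c^\infty(\mathbb R^3)$ with $\operatorname{div}\phi_u=0$. Multiply $\phi$ by a fixed cutoff equal to $1$ on a large ball containing the obstacle, and correct the divergence on a spherical shell by (F2). This gives $\phi'$, supported in a fixed ball, with $\phi-\phi'\in\mathcal V$ and $\|\nabla\phi'\|_2\lesssim\|\nabla\phi\|_2$. Hence
$$
\Big|\int y\cdot(U\cdot\nabla)\phi\Big|\lesssim(N+\|y\|_6)\|\nabla\phi\|_2 .
$$
Cutting off a vector potential extends this to $\phi_u=\mathbb P\psi$ with $\psi\in C_c^\infty$, since the gradients converge in $L^2\cap L^{6/5}$. ∎

**Lemma 2.** *For $\Lambda\in\mathcal H'$ there is a unique $y=\mathcal O\Lambda\in\mathcal H$ with*
$$
\mathfrak a(y,\phi)-\int y\cdot(U\cdot\nabla)\phi=\Lambda(\phi)\qquad(\phi\in\mathcal V).
$$
*It satisfies $\mathfrak a(y,y)=\Lambda(y)$ and $\|\nabla y\|_2+\|U\cdot\nabla y\|_{\dot H^{-1}}+\|y\|_4\lesssim\|\Lambda\|$.*

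*Proof.* Lax–Milgram gives the lemma in case (B). By exhaustion it also gives existence in case (E). For any solution in case (E), Lemma 1(b) gives $U\cdot\nabla y\in\dot H^{-1}(\mathbb R^3)$. By (F1) we may then take $\phi=y$, and the drift term vanishes by Plancherel's theorem. This proves the identity and uniqueness. The bounds follow from the identity and Lemma 1. ∎

For $Z\in L^4$ and $0\le\tau\le1$, define
$$
\Lambda_\tau(Z)(\phi)=\tau\int_\Omega Z\cdot(Z_u\cdot\nabla)\phi-\mathfrak a(y_0,\phi)-\int_\Omega(U\cdot\nabla y_0)\cdot\phi,
$$
$$
\mathcal K=\{(\tau,y)\in[0,1]\times L^4:\ y=\mathcal O\Lambda_\tau(y_0+y)\}.
$$
Then $(1,y)\in\mathcal K$ if and only if $y_0+y\in\mathcal S$.

**Lemma 3.** *$\mathcal K$ is compact in $[0,1]\times L^4$.*

*Proof.* Let $(\tau,y)\in\mathcal K$ and $W=u_0+u$. Then $\int y\cdot(W\cdot\nabla)y=0$. Indeed, the error from a cutoff $\chi(x/R)$ is at most $C\|W\|_4\|y\|^2_{L^{24/5}(|x|>R)}$, which tends to zero. Lemma 2 therefore gives
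$$
\mathfrak a(y,y)=\tau\int y_0\cdot(W\cdot\nabla)y-\mathfrak a(y_0,y)-\int(U\cdot\nabla y_0)\cdot y. \tag{2.5}
$$
This holds separately for the velocity and the temperature, since $\mathcal O$ does not couple them. The velocity identity and (F3) bound $\|\nabla u\|_2$. The temperature identity then bounds $\|\nabla\theta\|_2$. In case (E), Lemmas 1 and 2 give $\|y\|_4\lesssim(1+\|y\|_4^2)^{1/4}$. So in both cases $\|y\|_4$ and $\|U\cdot\nabla y\|_{\dot H^{-1}}$ are bounded on $\mathcal K$.

Any sequence in $\mathcal K$ has a subsequence converging weakly in $\mathcal H$ and strongly in $L^4_{\rm loc}$. Its limit lies in $\mathcal K$. The right side of (2.5) converges because $y_0$ has bounded support. Hence the convergence is strong in $\mathcal H$. It is then strong in $L^4$, by Lemma 1(a) in case (E). ∎

## 3. The linear kinetic problem

Let $\gamma_\pm=\{x\in\partial\Omega,\ \pm\xi\cdot n>0\}$. Write $|\cdot|_\pm$ for the norm of $L^2(\gamma_\pm,|\xi\cdot n|\,dv\,dS)$, and $|\cdot|_s$ for that of $L^s(\partial\Omega)$. With $\int_\pm$ denoting integration over $\{\pm\xi\cdot n>0\}$, put
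$$
j_\pm=\int_\pm\mu|\xi\cdot n|\,dv,\qquad \alpha=(j_+/j_-)^{1/2},
$$
$$
z=z[f]=j_+^{-1}\int_+f\sqrt\mu\,\xi\cdot n\,dv,\qquad Jr=\int_-r\sqrt\mu\,|\xi\cdot n|\,dv .
$$
Then $j_\pm=(2\pi)^{-1/2}+O(\varepsilon)$, and $j_+=j_-$ in case (B). Consider
$$
\lambda f+\xi\cdot\nabla f+\varepsilon^{-1}Lf=g,\qquad f=\alpha z\sqrt\mu+r\ \text{ on }\gamma_- . \tag{3.1}
$$
The factor $\alpha$ makes the boundary condition dissipative for every $U$. If $\|f\|_2+\|g\|_*<\infty$, Green's formula gives
$$
\lambda\|f\|_{L^2}^2+\varepsilon^{-1}(Lf,f)+\tfrac12|f-z\sqrt\mu|_+^2=(g,f)+\int_{\partial\Omega}\alpha z\,Jr\,dS+\tfrac12|r|_-^2. \tag{3.2}
$$

**Lemma 4.** *Let $f\in\mathcal W$ solve (3.1) with $\lambda\ge0$ and with $L$ replaced by $\nu-\sigma K$, where $0\le\sigma\le1$. Then, uniformly in $\lambda$ and $\sigma$,*
$$
\|f\|_w\lesssim\ell(f)+\varepsilon\|\nu^{-1}g\|_w+\|r\|_w,\qquad \ell(f):=\sup_x\varepsilon^{-3/2}\|f\|_{L^2((B(x,\varepsilon)\cap\Omega)\times\mathbb R^3)} .
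$$

*Proof.* Put $H=\|f\|_w$ and $G=\varepsilon\|\nu^{-1}g\|_w+\|r\|_w$. Let $t_b\le\infty$ be the backward exit time from $\Omega$. Almost everywhere in $\Omega\times\mathbb R^3$ and on $\gamma_+$, Duhamel's formula gives
$$
w|f|\lesssim e^{-\nu_0t_b/\varepsilon}|z|_\infty+G+wI,\qquad I=\varepsilon^{-1}\int_0^{t_b}e^{-\nu_0t/\varepsilon}|Kf(x-t\xi,v)|\,dt. \tag{3.3}
$$
Note that $wI\lesssim\|Kf\|_w\lesssim H$.

Let $\varphi(x)=\|f(x,\cdot)\|_{L^2_v}$, extended by zero. By (2.1), $|Kf|\lesssim\varphi\lesssim H$. A change of variables gives
$$
\|\varphi(x-\varepsilon t\xi)\|_{L^2(|v|\le N)}\lesssim\min\{N^{3/2}H,\ t^{-3/2}(1+tN)^{3/2}\ell(f)\}.
$$
Apply Minkowski's inequality, using the first bound for small $t$ and the second otherwise. For all $\delta,N>0$ and $x\in\overline\Omega$ we obtain
$$
\|I(x,\cdot)\|_{L^2(|v|\le N)}\le\delta H+C_{\delta,N}\,\ell(f). \tag{3.4}
$$

On $\gamma_+$, the interior ball condition gives $t_b\gtrsim\xi\cdot n/|\xi|^2$. Therefore
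$$
\sup_{x\in\partial\Omega}\int_+e^{-\nu_0t_b/\varepsilon}\sqrt\mu\,\xi\cdot n\,dv\to0\qquad(\varepsilon\to0). \tag{3.5}
$$
Insert (3.3) in the definition of $z$. Absorb the first term by (3.5). Use (3.4) for $|v|\le N$ and Gaussian decay for $|v|>N$. For every $\delta>0$ this gives
$$
|z|_\infty\le\delta H+C_\delta(\ell(f)+G).
$$

Next, $w|Kf|\lesssim H/N'$ for $|v|\ge N'$, by (2.1). For $|v|\le N'$, insert (3.3) in $Kf=\int\mathsf kf\,dv'$. The part $|v'|>N\gg N'$ is an arbitrarily small multiple of $H$. On $|v'|\le N$, use Cauchy–Schwarz and (3.4) for the term $I$. Thus
$$
\|Kf\|_w\le C|z|_\infty+\delta H+C_\delta(\ell(f)+G).
$$
Finally, (3.3) gives $H\lesssim|z|_\infty+G+\|Kf\|_w$. Choose $\delta$ small. ∎

Let $\mathcal D$ be the Banach space of data $d=(g,r)$ with norm
$$
[\![d]\!]=\|g\|_*+\varepsilon^{-1}\|Pg\|_{6/5}+\varepsilon^{3/2}\|\nu^{-1}g\|_w+\varepsilon^{-1/2}|r|_-+\varepsilon^{-1}|Jr|_2+\varepsilon^{1/2}\|r\|_w .
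$$
In case (B) we also require $Jr=0$ and $\iint g\sqrt\mu=0$. From now on, functions on $\Omega$ are extended by zero to $\mathbb R^3$.

**Proposition 5.** *There is a linear map $S:\mathcal D\to\mathcal W$ such that $f=Sd$ solves (3.1) with $\lambda=0$, satisfies (3.2) with "$\le$", and has $\iint f\sqrt\mu=0$ in case (B). If $[\![d]\!]\le1$, then:*

*(a) $\varepsilon^{-1}\|f^\perp\|_2+\|f\|_4+\|f\|_6+\varepsilon^{1/2}\|f\|_w+|z|_2\lesssim1$.*

*(b) On $\mathbb R^3$, $y[f]=y_1+y_2$, where*
$$
\|\nabla y_1\|_2+\|U\cdot\nabla y_1\|_{\dot H^{-1}}\lesssim1,\qquad \|y_2\|_4\lesssim\varepsilon^{1/8}.
$$
*Here $y_1=\mathcal I(g-\varepsilon^{-1}Lf)$, for a linear operator $\mathcal I$ independent of $\varepsilon$ with $\|\nabla\mathcal Ih\|_2\lesssim\|h\|_*$.*

*(c) $\|f^\perp\|_4+\|p-\bar p\|_4\lesssim\varepsilon^{1/4}$. In case (E), $|z|_2\lesssim\varepsilon^{1/8}$.*

*Moreover, $Sd$ is the only solution in $\mathcal W$ with $\|f^\perp\|_2+\|f\|_4<\infty$ and, in case (B), $\iint f\sqrt\mu=0$.*

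*Proof.* **Step 1: existence for $0<\lambda\le1$.** Fix $\varepsilon$ and $\lambda$, and replace $L$ by $L_\sigma=\nu-\sigma K$. We work in the Banach space of $f\in\mathcal W$ with $\|f\|_2+\|\xi\cdot\nabla f\|_*<\infty$. The data are measured by $N=\|g\|_*+\|\nu^{-1}g\|_w+\|r\|_w$.

For $\sigma=0$, integration along characteristics reduces (3.1) to an equation for $z\in L^\infty(\partial\Omega)$. It is a contraction by (3.5). Young's inequality on each characteristic gives $\|f\|_2<\infty$.

For all $\sigma\in[0,1]$, we have $(L_\sigma f,f)\ge\max\{0,\|f\|_2^2-C\|f\|_{L^2}^2\}$. So (3.2) and Lemma 4 give $\|f\|_2^2\le C_{\varepsilon,\lambda}N(\|f\|_2+N)$. Lemma 4 and the equation bound the remaining norms, uniformly in $\sigma$. The method of continuity gives a unique solution for $\sigma=1$. In case (B), integrating the equation against $\sqrt\mu$ gives $\iint f\sqrt\mu=0$, that is, $\bar p=\bar\theta$.

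In Steps 2–4, let $[\![d]\!]\le1$ and put
$$
D=1+\varepsilon^{-1}\|f^\perp\|_2+\varepsilon^{-1/2}|f-z\sqrt\mu|_++(\lambda/\varepsilon)^{1/2}\|f\|_{L^2},
$$
$$
D'=D+\varepsilon^{1/2}|z|_2,\qquad H=\varepsilon^{1/2}\|f\|_w,\qquad h=g-\lambda f-\varepsilon^{-1}Lf .
$$
Then $\xi\cdot\nabla f=h$ in $\Omega$, and $\|h\|_*\lesssim D$.

**Step 2: a trace inequality.** For small $\delta$, let $\Omega_\delta=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<\delta\}$. Let $n_\delta$ be a bounded extension of $n$ that vanishes on $\Omega\setminus\Omega_\delta$, with $|\nabla n_\delta|\lesssim\delta^{-1}$. Apply Green's formula to $1_{|v|\le1}(\xi\cdot n_\delta)f^2$. The boundary term is $\int_{\partial\Omega}\int_{|v|\le1}(\xi\cdot n)^2f^2$, and so
$$
|z|_2^2\lesssim\delta^{-1}\|f\|^2_{L^2(\Omega_\delta\times\mathbb R^3)}+(\delta+\varepsilon)D^2. \tag{3.6}
$$
With $\delta$ fixed, this gives $|z|_2\lesssim\|f\|_6+D$.

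**Step 3: velocity and temperature.** The zero extension of $f$ satisfies
$$
\xi\cdot\nabla f=h-(\xi\cdot n)f\,dS\qquad\text{in }\mathbb R^3. \tag{3.7}
$$
Test in $v$ with $\Psi=(\mathsf A,\mathsf B)$. Both $c\cdot\nabla Pf$ and $(\xi\cdot n)z\sqrt\mu$ lie in $\ker L$, so they drop out. We obtain
$$
\mathcal Ey:=\Big(\nabla u+\nabla u^T-\tfrac23(\operatorname{div}u)I,\ \tfrac52\nabla\theta\Big)=\langle\Psi,h\rangle-\operatorname{div}\langle\Psi\xi,f^\perp\rangle-b\,dS, \tag{3.8}
$$
where $b=\langle\Psi\,\xi\cdot n,f-z\sqrt\mu\rangle$. The boundary condition gives $|b|_2\lesssim\varepsilon^{1/2}D'$. Also $|b|_\infty\lesssim\varepsilon^{-1/2}H$. Interpolation yields
$$
|b|_4\lesssim D'^{1/2}H^{1/2},\qquad \|f^\perp\|_6\lesssim D^{1/3}H^{2/3}.
$$

The symbol of $\mathcal E$ is injective, since
$$
|k\otimes a+a\otimes k-\tfrac23(k\cdot a)I|^2=2|k|^2|a|^2+\tfrac23|k\cdot a|^2 .
$$
Its left inverse $(\mathcal E^*\mathcal E)^{-1}\mathcal E^*$ is a multiplier of degree $-1$, smooth away from $0$. Apply it to the first term on the right of (3.8) to define $y_1=\mathcal Ih$. Apply it to the other two terms to define $y_2$.

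The trace maps $\dot H^1(\mathbb R^3)\to L^2(\partial\Omega)$ and $\dot W^{1,6/5}(\mathbb R^3)\to L^{4/3}(\partial\Omega)$ are bounded. By duality,
$$
\|b\,dS\|_{\dot H^{-1}}\lesssim|b|_2,\qquad \|b\,dS\|_{\dot W^{-1,6}}\lesssim|b|_4 .
$$
The Calderón–Zygmund theorem now gives
$$
\|\nabla y_1\|_2\lesssim D,\qquad \|y_2\|_2\lesssim\varepsilon^{1/2}D',\qquad \|y_2\|_6\lesssim D^{1/3}H^{2/3}+D'^{1/2}H^{1/2}. \tag{3.9}
$$
The difference $y-y_1-y_2$ is a polynomial in $L^6$, hence zero.

**Step 4: closing the estimate.** The momentum equation in $\Omega$ is
$$
\nabla p=\langle v\sqrt\mu,g\rangle-\lambda u-\operatorname{div}\langle\mathsf A,f^\perp\rangle-c\cdot\nabla u. \tag{3.10}
$$
By (2.4) and $\bar p=\bar\theta$, we get $\|p\|_6\lesssim D+\|f^\perp\|_6+\|y\|_6$. Hence
$$
\|f\|_6\lesssim D+D^{1/3}H^{2/3}+D'^{1/2}H^{1/2}.
$$
Since $\ell(f)\lesssim\varepsilon^{-1/2}\|f\|_6$, Lemma 4 gives $H\lesssim\|f\|_6+1$. Young's inequality and Step 2 then give $\|f\|_6+H+|z|_2\lesssim D'$. In particular, $D'\lesssim D$. Dividing (3.2) by $\varepsilon$, we find
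$$
D^2\lesssim D+\|f\|_6+|z|_2\lesssim D .
$$
All these quantities are therefore bounded uniformly in $\lambda$ and $\varepsilon$.

Define $Sd$ as the weak-* limit of the solutions along a fixed ultrafilter $\lambda\to0$. This makes $S$ linear. The traces converge weak-*, by Green's formula. The equation, the boundary condition, the bounds and the energy inequality pass to the limit. Steps 2 and 3 apply to the limit, with $\lambda=0$ and $D'+H\lesssim1$. Interpolation gives $\|y_2\|_4\lesssim\varepsilon^{1/8}$ and $\|f^\perp\|_4\lesssim\varepsilon^{1/4}$. In case (B), this proves (a) and (b).

**Step 5: the $L^4$ bound in case (E).** Test (3.7) with $v\sqrt\mu$ and $\frac13|v|^2\sqrt\mu$. This gives
$$
c\cdot\nabla u+\nabla p=G_1,\qquad c\cdot\nabla p+\tfrac53\operatorname{div}u=G_2\qquad\text{in }\mathbb R^3,
$$
where
$$
\|G_i\|_{\dot H^{-1}}\lesssim\|Pg\|_{6/5}+\|f^\perp\|_2+|f|_++|f|_-\lesssim1 .
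$$
It follows that
$$
\big(\Delta-\tfrac35(c\cdot\nabla)^2\big)p=\operatorname{div}G_1-\tfrac35c\cdot\nabla G_2 .
$$
The operator on the left is uniformly elliptic, and $p,u\in L^6$. Therefore
$$
\|p\|_2+\|(1-\mathbb P)u\|_2\lesssim1. \tag{3.11}
$$
In either case, testing (3.1) with $\varepsilon^{-1}\mathfrak m(\phi)$ for $\phi\in\mathcal V$ gives
$$
-\big(\varepsilon^{-1}f^\perp,v\cdot\nabla\mathfrak m(\phi)\big)-\int y\cdot(U\cdot\nabla)\phi+\int p\,U\cdot\nabla\phi_\theta=\varepsilon^{-1}\big(Pg,\mathfrak m(\phi)\big). \tag{3.12}
$$
By (3.11), (3.12) and Lemma 1(b), $\|U\cdot\nabla y\|_{\dot H^{-1}}\lesssim1$. The same bound holds for $y_1$, because $\|y_2\|_2\lesssim1$. Lemma 1(a) gives $\|y_1\|_4\lesssim1$. Since $p$ is bounded in $L^2\cap L^6$, (a) and (b) follow.

**Step 6: proof of (c).** Interpolation gives $\|Pg\|_{12/7}\lesssim\varepsilon^{1/4}$. Then (3.10) and (2.4) give $\|p-\bar p\|_4\lesssim\varepsilon^{1/4}$.

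Outside $\Omega$ we have $y_1=-y_2$. Integration along normals therefore yields
$$
\|y_1\|_{L^2(\Omega_\delta)}\lesssim\|y_2\|_2+\delta\|\nabla y_1\|_2 .
$$
In case (E) we have $\bar p=0$, so $\|f\|_{L^2(\Omega_\delta\times\mathbb R^3)}\lesssim\varepsilon^{1/4}+\delta$. Take $\delta=\varepsilon^{1/4}$ in (3.6).

**Step 7: uniqueness.** Let $f$ be a solution in the stated class with $d=0$. In case (B), (3.2) gives $f^\perp=0$ and $b=0$. Then (3.8) gives $y=0$.

In case (E), take $U$ parallel to the first axis. The proof of (3.11) shows that $p\in L^2$. Since $\int v(Pf)^2dv=2pu$, we can write
$$
\int\xi f^2dv=c\,a_1+a_2,\qquad a_1\in L^2,\quad a_2\in L^{4/3}.
$$
Localize the energy identity with $\chi_R=\chi(x_1/R^2,x_2/R,x_3/R)$, where $\chi\in C_c^\infty$ is nonnegative and equals $1$ near $0$. The norms $\|\partial_1\chi_R\|_2$ and $\|\nabla\chi_R\|_4$ are bounded, and the support of $\nabla\chi_R$ escapes to infinity. So the error tends to zero, and $f^\perp=0$. Then $\mathcal Ey=0$ in $\Omega$. Thus $\theta$ is constant and $u$ is a conformal Killing field, hence a polynomial. Since $y\in L^4$, we get $y=0$.

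In both cases (3.10) shows that $p$ is constant, and therefore $p=0$. ∎

## 4. Strong convergence for the linear problem

**Lemma 6.** *Let $\varepsilon\to0$ along a sequence, and let $d_\varepsilon=(g_\varepsilon,r_\varepsilon)$ satisfy*
$$
[\![d_\varepsilon]\!]\lesssim1,\qquad \|g_\varepsilon^\perp-g^0\|_*\to0,\qquad Pg_\varepsilon=\varepsilon g^1,\qquad \varepsilon^{-1/2}|r_\varepsilon|_-\to0 .
$$
*Here $g^1$ is fixed, and $g^1=0$ in case (B). Then $y[Sd_\varepsilon]\to\mathcal O\Lambda$ strongly in $L^4$, where*
$$
\Lambda(\phi)=\big(L^{-1}g^0,v\cdot\nabla\mathfrak m(\phi)\big)+\big(g^1,\mathfrak m(\phi)\big).
$$

*Proof.* Put $q_\varepsilon=\varepsilon^{-1}(Sd_\varepsilon)^\perp$. By Proposition 5, along a subsequence, $q_\varepsilon\rightharpoonup q$ for $\|\cdot\|_2$ and $y_1\rightharpoonup y$ in $\dot H^1$. The limit $y$ vanishes outside $\Omega$. Also, $Sd_\varepsilon$ converges weakly to $\mathfrak m(y)$ plus a constant multiple of $\sqrt\mu$, and this constant is zero in case (E). The equation gives
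$$
v\cdot\nabla\mathfrak m(y)+Lq=g^0. \tag{4.1}
$$
Applying $P$ gives $\operatorname{div}u=0$, so $y\in\mathcal H$. Passing to the limit in (3.12) and using (2.3), we find $y=\mathcal O\Lambda$.

By (4.1), the identity $\mathfrak a(y,y)=\Lambda(y)$ is equivalent to
$$
(Lq,q)=(g^0,q)+(g^1,\mathfrak m(y)).
$$
Now divide the kinetic energy inequality by $\varepsilon$. The term $\varepsilon^{-1}\int\alpha z\,Jr_\varepsilon$ vanishes in case (B). In case (E) it is $O(\varepsilon^{1/8})$, by Proposition 5(c). Hence
$$
\limsup\,(Lq_\varepsilon,q_\varepsilon)\le(g^0,q)+(g^1,\mathfrak m(y))=(Lq,q).
$$
So $q_\varepsilon\to q$ strongly. Consequently $y_1=\mathcal I(g_\varepsilon-Lq_\varepsilon)\to y$ strongly in $\dot H^1$. Proposition 5(b) now gives convergence in $L^4(\Omega)$, by Lemma 1(a) in case (E) and by Hölder's inequality in case (B). The limit does not depend on the subsequence. ∎

## 5. The nonlinear problem as a fixed-point equation

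### The boundary condition

Put $f_0=\mathfrak m(y_0)+\bar\theta_0\sqrt\mu$, $F_0=\mu+\varepsilon\sqrt\mu f_0$ and $\rho_0=\bar\theta_0-\theta_0$. We seek $f=f_0+Sd$. The boundary condition in (1.1) holds exactly when $r=r_0+\beta z[Sd]$, where
$$
r_0=\frac1{\varepsilon\sqrt\mu}\Big(M_w\int_+F_0\,\xi\cdot n\,dv-F_0\Big),\qquad \beta=\frac{j_+M_w}{\sqrt\mu}-\alpha\sqrt\mu .
$$
On $\partial\Omega$, Taylor's formula gives $F_0=M_{1+\varepsilon\rho_0,\varepsilon u_w,T_w}+O(\varepsilon^2\mu^{3/4})$. This Maxwellian satisfies the boundary condition exactly. Therefore
$$
|r_0|+|\beta|\lesssim\varepsilon\mu^{1/4}.
$$
Direct integration gives $Jr_0=\varepsilon\rho_0U\cdot n$ and $J\beta=j_+-\alpha j_-$. Both fluxes are $O(\varepsilon)$, and both vanish in case (B). By Proposition 5(a) and (c),
$$
[\![(0,r_0)]\!]\lesssim1,\qquad [\![(0,\beta z[Sd])]\!]\lesssim\varepsilon^{1/8}[\![d]\!]. \tag{5.1}
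$$

### Main term and remainder

For $Z\in L^4\cap L^\infty$, define
$$
\mathsf d(Z)=\big(\Gamma(\mathfrak m(Z),\mathfrak m(Z))-\xi\cdot\nabla f_0,\ r_0\big)\in\mathcal D .
$$
We have $P(\xi\cdot\nabla f_0)=\varepsilon U\cdot\nabla f_0$. Hence there is $C_0\ge1$ such that
$$
[\![\mathsf d(0)]\!]\le C_0,\qquad \|y[Sd]\|_4\le C_0[\![d]\!], \tag{5.2}
$$
$$
[\![\mathsf d(Z)-\mathsf d(Z')]\!]\le C_0\big\||Z+Z'||Z-Z'|\big\|_2+C_0\varepsilon^{3/2}\|Z+Z'\|_\infty\|Z-Z'\|_\infty. \tag{5.3}
$$
Enlarge $C_0$ so that the same bounds hold for $\Lambda_\tau$, $\mathcal O$ and $\mathcal H'$ in place of $\mathsf d$, $y[S\,\cdot\,]$ and $\mathcal D$, without the $L^\infty$ term.

For $f=f_0+Sd$, let $\zeta=\max\{-f-\varepsilon^{-1}\sqrt\mu,0\}$, and put
$$
\mathcal N(d)=\big(\Gamma(f+\zeta,f+\zeta)-\Gamma(Pf,Pf),\ \beta z[Sd]\big).
$$
We shall solve
$$
d=\mathsf d(y_0+y[Sd])+\mathcal N(d). \tag{5.4}
$$

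**Lemma 7.** *Fix $R_1>0$. On the ball $[\![d]\!]\le R_1$, the supremum norm and the Lipschitz constant of $\mathcal N$ tend to zero with $\varepsilon$. For small $\varepsilon$, every solution of (5.4) in this ball gives a function $f$ with the properties in part 1 of the Theorem.*

*Proof.* **Smallness.** On the ball, $\|f\|_w\lesssim\varepsilon^{-1/2}$. Hence $\zeta$ vanishes for $|v|<N_\varepsilon$, where $N_\varepsilon\to\infty$. Also $|\zeta|\le|f|$. For two points of the ball, $|\zeta-\zeta'|\le1_{|v|\ge N_\varepsilon}|f-f'|$. So $a=f^\perp+\zeta$ satisfies
$$
|a|_\nu\le2|f^\perp|_\nu+o(1)|Pf|_\nu,\qquad |a-a'|_\nu\le2|(f-f')^\perp|_\nu+o(1)|P(f-f')|_\nu .
$$
The first component of $\mathcal N(d)$ is $\Gamma(2Pf+a,a)$. Its difference at two points is
$$
2\Gamma(P(f-f'),a)+\Gamma(2Pf'+a+a',a-a').
$$
Apply (2.2). Products with a $\perp$ factor are estimated in $L^2\times L^\infty$, and gain $\varepsilon\cdot\varepsilon^{-1/2}$. The other products are estimated in $L^4\times L^4$, and carry the factor $o(1)$. The weighted supremum part of the norm gains $\varepsilon^{3/2}\varepsilon^{-1}$. Together with (5.1), this proves the first assertion.

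**Positivity.** A solution of (5.4) satisfies the boundary condition in (1.1), the bound (1.4), the mass condition in case (B), and
$$
\xi\cdot\nabla f+\varepsilon^{-1}Lf=\Gamma(f+\zeta,f+\zeta).
$$
Put $\Phi=f+\varepsilon^{-1}\sqrt\mu$, whose negative part is $\zeta$. Then
$$
\xi\cdot\nabla\Phi=\Gamma(\Phi^+,\Phi^+)+\varepsilon^{-1}L\zeta .
$$
Where $\Phi<0$, the loss part of $\Gamma(\Phi^+,\Phi^+)$ vanishes, so this term is nonnegative. Consequently
$$
\xi\cdot\nabla\zeta+\varepsilon^{-1}\nu\zeta\le\varepsilon^{-1}1_{|v|\ge N_\varepsilon}|K\zeta| .
$$
On $\gamma_-$,
$$
w\zeta\le w\mu^{-1/2}M_w\int_+\zeta\sqrt\mu\,\xi\cdot n\,dv\le o(1)\|\zeta\|_w .
$$
Integrating along characteristics and using (2.1), we get $\|\zeta\|_w\le(o(1)+C/N_\varepsilon)\|\zeta\|_w$. Thus $\zeta=0$. So $F\ge0$ and (1.1) holds.

**Decay in case (E).** Let $\chi_R$ be a cutoff that vanishes for $|x|<R$ and equals $1$ for $|x|>2R$, with $|\nabla\chi_R|\lesssim R^{-1}$. Lemma 4, applied to $\chi_Rf$, gives
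$$
\|\chi_Rf\|_w\lesssim\varepsilon^{-1/2}\|\chi_Rf\|_6+\varepsilon\|f\|_w\big(\|\chi_Rf\|_w+R^{-1}\big).
$$
Since $\varepsilon\|f\|_w\lesssim\varepsilon^{1/2}$, we may absorb $\|\chi_Rf\|_w$ on the left and let $R\to\infty$. ∎

## 6. Proof of the Theorem

### Step 1: the partition

By Lemma 3, choose $R_0\ge2$ such that $\|y_0\|_4\le R_0$ and $\|y\|_4\le R_0-1$ on $\mathcal K$. Put
$$
\delta=\frac1{32C_0^2},\qquad R_1=C_0(1+9R_0^2)+1,\qquad \omega=\min\Big\{\frac1{R_1},\frac1{48C_0R_0}\Big\}.
$$
Again by Lemma 3, there is a cube $\mathcal Q\supset\operatorname{supp}y_0$ such that
$$
\|y\|_{L^4(\mathcal Q^c)}\le\delta/2\qquad\text{for all }(\tau,y)\in\mathcal K. \tag{6.1}
$$
Cut $\mathcal Q$ into equal cubes of side $l$. Let $\Pi y$ equal the average of $y$ on each small cube, and $0$ outside $\mathcal Q$. The operator $\Pi$ has norm $1$ on $L^4$, and its range $\mathbb E$ is finite-dimensional.

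The Poincaré–Sobolev inequality on each cube gives $\|(1-\Pi)a\|_{L^4(\mathcal Q)}\lesssim l^{1/4}\|\nabla a\|_2$. By Lemma 2 and Proposition 5(b), we can fix $l$ so that, for all small $\varepsilon$,
$$
\|(1-\Pi)y[Sd]\|_{L^4(\mathcal Q)}\le\omega[\![d]\!],\qquad \|(1-\Pi)\mathcal O\Lambda\|_{L^4(\mathcal Q)}\le\omega\|\Lambda\|. \tag{6.2}
$$

Let $\mathcal Ta=a\min\{1,\delta/\|a\|_4\}$. This retraction is $2$-Lipschitz on $L^4$. For $e\in\mathbb E$ with $\|e\|_4\le R_0$, set
$$
Z(e,y)=y_0+e+1_{\mathcal Q}(1-\Pi)y+\mathcal T(1_{\mathcal Q^c}y).
$$
Then
$$
Z(e,y)=y_0+y\qquad\text{if }e=\Pi y\text{ and }\|y\|_{L^4(\mathcal Q^c)}\le\delta. \tag{6.3}
$$

### Step 2: contraction with prescribed averages

On the balls of radius $R_1$ in $\mathcal D$ and $\mathcal H'$, consider the maps
$$
d\mapsto\mathsf d\big(Z(e,y[Sd])\big)+\mathcal N(d),\qquad \Lambda\mapsto\Lambda_\tau\big(Z(e,\mathcal O\Lambda)\big). \tag{6.4}
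$$
Let $Z,Z'$ correspond to $d,d'$. By (6.2), $\|Z\|_4\le2R_0+2\le3R_0$. Estimating separately on $\mathcal Q$ and $\mathcal Q^c$, we get
$$
C_0\big\||Z+Z'||Z-Z'|\big\|_2\le C_0(6R_0\omega+4\delta C_0)[\![d-d']\!]\le\tfrac14[\![d-d']\!].
$$
The scalar factor in $\mathcal T$ is $\delta^{-1}$-Lipschitz, and $\mathbb E$ is fixed. Hence
$$
\|Z\|_\infty\lesssim\varepsilon^{-1/2},\qquad \|Z-Z'\|_\infty\lesssim\varepsilon^{-1/2}[\![d-d']\!].
$$
By (5.2), (5.3) and Lemma 7, the first map in (6.4) is a $\frac12$-contraction of its ball for small $\varepsilon$. The same estimates apply to the second map.

Call the fixed points $d_\varepsilon(e)$ and $\Lambda^\tau(e)$, and put
$$
y_\varepsilon(e)=y[Sd_\varepsilon(e)],\qquad y^\tau(e)=\mathcal O\Lambda^\tau(e).
$$
Both are Lipschitz in $e$ with values in $L^4$, uniformly in $\varepsilon$ and $\tau$. The second is continuous in $(\tau,e)$.

### Step 3: convergence of the reduced maps

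We claim that
$$
\sup_{\|e\|_4\le R_0}\|y_\varepsilon(e)-y^1(e)\|_4\to0. \tag{6.5}
$$
By equicontinuity it suffices to fix $e$. Put
$$
Z=Z(e,y^1(e)),\qquad \hat d_\varepsilon=\mathsf d\big(Z1_{|Z|\le\varepsilon^{-1/2}}\big).
$$
Then $[\![\hat d_\varepsilon]\!]\le R_1$ for small $\varepsilon$. Apply Lemma 6 with
$$
g^0=\Gamma(\mathfrak m(Z),\mathfrak m(Z))-v\cdot\nabla f_0,\qquad g^1=-U\cdot\nabla f_0 .
$$
By (2.3), $y[S\hat d_\varepsilon]\to\mathcal O\Lambda_1(Z)=y^1(e)$ in $L^4$. By (5.3) and Lemma 7, the first map in (6.4) therefore moves $\hat d_\varepsilon$ by $o(1)$. Since it is a $\frac12$-contraction, $[\![d_\varepsilon(e)-\hat d_\varepsilon]\!]\to0$. This proves (6.5).

### Step 4: existence and convergence

Consider the relatively open set
$$
\mathcal G=\{(\tau,e)\in[0,1]\times\mathbb E:\ \|e\|_4<R_0,\ \|y^\tau(e)\|_{L^4(\mathcal Q^c)}<\delta\},
$$
with slices $\mathcal G_\tau$. Suppose $(\tau,e)\in\overline{\mathcal G}$ and $e=\Pi y^\tau(e)$. By (6.3), $(\tau,y^\tau(e))\in\mathcal K$. By (6.1) and the choice of $R_0$, it follows that $(\tau,e)\in\mathcal G$. Thus $e-\Pi y^\tau(e)$ has no zero on the relative boundary of $\mathcal G$.

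For $\tau=0$, the map $y^0(\cdot)$ is constant and $\Pi y^0\in\mathcal G_0$. Homotopy invariance of the Brouwer degree, in its form for variable domains, gives
$$
\deg(\mathrm{Id}-\Pi y^1,\mathcal G_1,0)=\deg(\mathrm{Id}-\Pi y^0,\mathcal G_0,0)=1 .
$$
By (6.5), $\mathrm{Id}-\Pi y_\varepsilon$ also has degree $1$ on $\mathcal G_1$ for small $\varepsilon$. So it has a zero $e_\varepsilon\in\mathcal G_1$.

Every sequence $\varepsilon\to0$ has a subsequence with $e_\varepsilon\to e\in\overline{\mathcal G_1}$. By (6.5), $y_\varepsilon(e_\varepsilon)\to y^1(e)$ in $L^4$ and $e=\Pi y^1(e)$. Hence $(1,y^1(e))\in\mathcal K$. In view of (6.1), this shows that
$$
\|y_\varepsilon(e_\varepsilon)\|_{L^4(\mathcal Q^c)}<\delta\qquad\text{for all small }\varepsilon .
$$
By (6.3), $d_\varepsilon(e_\varepsilon)$ solves (5.4). Lemma 7 proves part 1, with $f_\varepsilon=f_0+Sd_\varepsilon(e_\varepsilon)$. Along the subsequence, Proposition 5(c) and $\bar p=\bar\theta$ give $\|f_\varepsilon-f_Y\|_4\to0$, where $Y=y_0+y^1(e)\in\mathcal S$.

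To prove (1.5), fix $a\in\mathbb R^3$ and a divergence-free $\psi\in C_c^\infty(\mathbb R^3)$ equal to $a$ near the obstacle. By conservation of momentum, the $a$-component of the left side of (1.5) equals
$$
\varepsilon^{-2}\int_\Omega\Big(\int\xi\otimes\xi F_\varepsilon\,d\xi\Big):\nabla\psi .
$$
Write $y[f_\varepsilon]=(u_\varepsilon,\theta_\varepsilon)$ and $\rho_\varepsilon=\langle\sqrt\mu,f_\varepsilon\rangle$. Up to a multiple of $I$,
$$
\varepsilon^{-2}\int\xi\otimes\xi F_\varepsilon\,d\xi=\varepsilon^{-1}\langle\mathsf A,f_\varepsilon\rangle+U\otimes u_\varepsilon+u_\varepsilon\otimes U+(1+\varepsilon\rho_\varepsilon)U\otimes U .
$$
In the sense of distributions in $\Omega$,
$$
\varepsilon^{-1}\langle\mathsf A,f_\varepsilon\rangle=\langle L^{-1}\mathsf A,\Gamma(f_\varepsilon,f_\varepsilon)-\xi\cdot\nabla f_\varepsilon\rangle\to u\otimes u-\tfrac13|u|^2I-\eta(\nabla u+\nabla u^T).
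$$
The limit is therefore $\int_\Omega[(U+u)\otimes(U+u)-\eta(\nabla u+\nabla u^T)]:\nabla\psi$. Integrate by parts, using (1.3), the smoothness of steady solutions up to the boundary, and $(U+u)\cdot n=0$. This gives (1.5) and proves part 2.

### Step 5: nondegenerate solutions

Let $Y=y_0+y^\sharp$ be nondegenerate, and put $e^\sharp=\Pi y^\sharp$. By (6.3) and uniqueness of the fixed point, $y^1(e^\sharp)=y^\sharp$. By (6.1), $\mathcal T$ acts as the identity near this point. So $y^1(\cdot)$ is $C^1$ near $e^\sharp$, by the implicit function theorem.

Suppose $\dot e=\Pi\dot y$, where $\dot y=Dy^1(e^\sharp)\dot e$. Differentiating the fixed-point equation gives $\dot y=\mathcal O\,D\Lambda_1(Y)\dot y$. Nondegeneracy gives $\dot y=0$, and hence $\dot e=0$. Thus $e^\sharp$ is an isolated zero of $\mathrm{Id}-\Pi y^1$, of index $\pm1$. By (6.5), the maps $\mathrm{Id}-\Pi y_\varepsilon$ have zeros $e_\varepsilon\to e^\sharp$. As in Step 4, these give solutions $f_\varepsilon\to f_Y$.

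Finally, suppose that two families $f_\varepsilon,f'_\varepsilon$ as in part 3 differ along a sequence $\varepsilon\to0$. By the uniqueness in Proposition 5, a suitable multiple $\dot f$ of their difference satisfies
$$
\dot f=S\dot d,\qquad \dot d=\big(\Gamma(f_\varepsilon+f_\varepsilon',\dot f),\ \beta z[\dot f]\big),\qquad [\![\dot d]\!]=1 .
$$
By Proposition 5, $\|\dot f\|_4$ is bounded. By Rellich's theorem, a subsequence converges in this norm on bounded sets to $\mathfrak m(\dot y)$ plus a constant multiple of $\sqrt\mu$. Since $f_\varepsilon+f'_\varepsilon\to2f_Y$ globally in $\|\cdot\|_4$, (2.2) gives
$$
\big\|\Gamma(f_\varepsilon+f_\varepsilon',\dot f)-2\Gamma(\mathfrak m(Y),\mathfrak m(\dot y))\big\|_*\to0 .
$$
By Lemma 6 and (5.1), $\dot y=\mathcal O\,D\Lambda_1(Y)\dot y$, so $\dot y=0$. Hence the $\|\cdot\|_*$ part of $[\![\dot d]\!]$ tends to zero. The other parts tend to zero by (2.2), (1.4) and (5.1). This contradicts $[\![\dot d]\!]=1$ and completes the proof. ∎

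## References

1. L. Arkeryd, A. Nouri, *On a Taylor–Couette type bifurcation for the stationary nonlinear Boltzmann equation*, J. Stat. Phys. 124 (2006).
2. C. Bardos, F. Golse, C. D. Levermore, *Fluid dynamic limits of kinetic equations I*, J. Stat. Phys. 63 (1991).
3. K. Carrapatoso, I. Gallagher, I. Tristani, *The Navier–Stokes limit of kinetic equations for low regularity data*, preprint (2025).
4. C. Cercignani, R. Illner, M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.
5. R. Esposito, Y. Guo, C. Kim, R. Marra, *Stationary solutions to the Boltzmann equation in the hydrodynamic limit*, Ann. PDE 4 (2018); arXiv:1502.05324.
6. R. Esposito, Y. Guo, R. Marra, *Hydrodynamic limit of a kinetic gas flow past an obstacle*, Comm. Math. Phys. 364 (2018); arXiv:1702.05656.
7. R. Esposito, J. L. Lebowitz, R. Marra, *Hydrodynamic limit of the stationary Boltzmann equation in a slab*, Comm. Math. Phys. 160 (1994).
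8. G. P. Galdi, *Further properties of steady-state solutions to the Navier–Stokes problem past a three-dimensional obstacle*, J. Math. Phys. 48 (2007).
9. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations: Steady-State Problems*, 2nd ed., Springer, 2011.
10. Y. Guo, *Decay and continuity of the Boltzmann equation in bounded domains*, Arch. Ration. Mech. Anal. 197 (2010).
11. Y. Guo, *The Vlasov–Poisson–Boltzmann system near Maxwellians*, Comm. Pure Appl. Math. 55 (2002).
12. Y. Guo, J. Jung, *Diffusive expansion of the Boltzmann equation for the flow past an obstacle*, arXiv:2410.22503.
13. L. Hörmander, *Estimates for translation invariant operators in $L^p$ spaces*, Acta Math. 104 (1960).
14. N. Jiang, C. Wang, K. Zhou, *The incompressible Navier–Stokes–Fourier limits from Boltzmann–Fermi–Dirac equation for low regularity data*, arXiv preprint (2025).
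15. J. Leray, *Étude de diverses équations intégrales non linéaires et de quelques problèmes que pose l'hydrodynamique*, J. Math. Pures Appl. 12 (1933).
16. S. Ukai, K. Asano, *Steady solutions of the Boltzmann equation for a gas flow past an obstacle I*, Arch. Ration. Mech. Anal. 84 (1983).
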